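\documentclass[reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\Omega}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Quantitative regularity in critical spaces]{Quantitative interior and
boundary regularity for the Navier-Stokes equations in the critical Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove explicit bounds for Leray-Hopf weak solutions of the Navier-Stokes
equations in $\R^d$ or $\R^d_+$, $d\ge3$, whose $L_d$ norms stay below a
constant $K$. Nothing is assumed about the pressure. We show that
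$\sqrt t\,|u(t,x)|$ is at most $\exp\exp(K^N)$ when $d=3$, and at most
$\exp\exp(K^{N\log K})$ when $d\ge4$. In the whole space this improves the triple
exponential bound of Tao and the quadruple exponential bound of Palasek. In the
half space it strengthens a qualitative theorem of Dong and Wang. In particular,
at a three-dimensional singularity the $L_3$ norm exceeds a power of a double
logarithm along a sequence of times.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\ge3$, and let $\W$ be either $\R^d$ or $\R^d_+=\{x_d>0\}$. We study the
unforced Navier-Stokes equations
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\quad \Div u=0
\quad\text{in }(0,T)\times\W,
\end{equation}
with $u(0,\cdot)=a$ and $u=0$ on $\partial\W$. They are invariant under the scaling
\begin{equation}\label{scaling}
u(t,x)\to\lambda u(\lambda^2t,\lambda x),\quad
p(t,x)\to\lambda^2p(\lambda^2t,\lambda x).
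\end{equation}

The Ladyzhenskaya-Prodi-Serrin criterion gives the regularity of Leray-Hopf
solutions in $L^t_rL^x_q$ when $2/r+d/q\le1$ and $q>d$. Our subject is the
endpoint condition
\begin{equation}\label{Ld}
\|u\|_{L^t_\infty L^x_d((0,T)\times\W)}\le K.
\end{equation}
Escauriaza, Seregin, and \v{S}ver\'ak \cite{ESS} proved that \eqref{Ld} implies
regularity in $\R^3$. For three-dimensional results with a boundary, see
\cite{Se05,BS}. Higher dimensions were first considered by Dong and Du \cite{DD}.
Dong and Wang \cite{DW} repaired a gap in that paper and included the half space.

\begin{theorem}[Dong and Wang]\label{thmDW}
Let $d\ge4$, and let $u$ be a Leray-Hopf weak solution satisfying \eqref{Ld}. If
$\W=\R^d_+$, suppose also that the $L_{2-1/d}$ norms of $p$ on unit cylinders are
uniformly bounded. Then $u$ lies in $L_{d+2}((0,T)\times\W)$ and is regular up to
the boundary. If $T=\infty$, it tends to zero uniformly as $t\to\infty$.
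\end{theorem}

This is the statement in the 2018 preprint. To our knowledge the journal version
keeps the pressure condition only for uniqueness and decay, so we claim no
novelty for qualitative regularity alone.

The proofs just mentioned use compactness and give no explicit bounds. Tao
\cite{Tao} obtained the first one, namely
$\sqrt t\,|u|\le\exp\exp\exp(K^N)$ in $\R^3$. Palasek \cite{Pa22} proved
$\sqrt t\,|u|\le\exp\exp\exp\exp(K^N)$ in $\R^d$, $d\ge4$. Bounds with fewer
exponentials were found under axial symmetry or with weighted norms in place of
$L_d$ \cite{Pa21,Pa22}. Tao's theorem has been refined, localized, and extended
to forced equations \cite{BP,Ba,BPo}, with a triple logarithm in the blow-up rate
under no further hypothesis. We are not aware of any explicit bound under
\eqref{Ld} up to a no-slip boundary.

Here are our results; the terminology is explained in Section \ref{sec2}. For
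$M\ge2$ put
\begin{equation}\label{Lambda}
\Lambda(M)=M^{N_0}\ \text{ if }d=3,\qquad
\Lambda(M)=M^{N_0\log M}\ \text{ if }d\ge4,
\end{equation}
where $N_0$ is a sufficiently large constant depending only on $d$.

\begin{theorem}\label{thm1}
Let $d\ge3$, $\W=\R^d$ or $\R^d_+$, $T\in(0,\infty]$, and $K\ge2$. Suppose $u$ is
a Leray-Hopf weak solution of \eqref{NS} satisfying \eqref{Ld}. Then $u$ is smooth
in $(0,T)\times\overline\W$, belongs to $L_{d+2}((0,T)\times\W)$, and is the only
Leray-Hopf solution with its initial data. Moreover,
\begin{equation}\label{main}
\|u(t)\|_{L_\infty(\W)}\le t^{-1/2}\exp\exp\Lambda(K),\quad 0<t<T.
\end{equation}
\end{theorem}

Theorem \ref{thm1} follows from an estimate that involves only the weak $L_d$
norm at earlier times.

\begin{theorem}\label{thm2}
Let $d\ge3$ and $\W=\R^d$ or $\R^d_+$. Suppose $u$ is a classical solution on
$[0,T]$ and, for some $M\ge2$,
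\begin{equation}\label{weak}
\sup_t\|u(t)\|_{d,\infty}\le M.
\end{equation}
Then for $d\le q<\infty$ and $0<t\le T$,
\[
\|u(t)\|_{L_\infty(\W)}\le
2t^{-1/2}\exp\Big(\big(e^{\Lambda(M)}\|u(t)\|_{d,q}\big)^q\Big).
\]
\end{theorem}

\begin{corollary}\label{cor}
Suppose a classical solution in $\R^d$ or $\R^d_+$ first blows up at
$T_*<\infty$. There is $c=c(d)>0$ such that
\[
\limsup_{t\uparrow T_*}\frac{\|u(t)\|_{L_d}}{\Phi(t)}=\infty,\qquad
\Phi(t)=\begin{cases}
\big(\log\log\frac1{T_*-t}\big)^c,&d=3,\\[2pt]
\exp\Big(c\sqrt{\log\log\log\frac1{T_*-t}}\Big),&d\ge4.
\end{cases}
\]
If in addition \eqref{weak} holds on $[0,T_*)$, then
\[
\liminf_{t\uparrow T_*}\frac{\|u(t)\|^d_{L_d}}{\log\frac1{T_*-t}}
\ge\tfrac12e^{-d\Lambda(M)}.
\]
\end{corollary}

For $d\ge4$ the function $\Phi$ outgrows every power of the triple logarithm,
while the rate in \cite{Pa22} is a power of the quadruple logarithm. In $\R^3$ the
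last assertion is due to Barker and Prange \cite{BP}, in a localized form but with
a doubly exponentially small constant. We have not been able to remove the factor
$\log M$ from \eqref{Lambda}, so for $d\ge4$ the bound \eqref{main} falls slightly
short of a double exponential. We do not know whether two exponentials are
needed in any dimension.

Let us outline the proof. As in \cite{Tao}, we show that a large value of $u(t)$
leaves a trace in $u(t)$ at every coarser scale, and then count the scales. As in
\cite{BP}, concentration is carried backward in time by local-in-space smoothing
\cite{JS,ABP}. One exponential in \cite{Tao} comes from the search for a regular
annulus around a given concentration. We avoid this search, because the location
of the trace does not matter. At each scale there are only polynomially many
persistent concentrations, and we take the \emph{highest} one. The half space
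above it meets neither the other concentrations nor $\partial\W$. If there is no
trace, a Carleman estimate in a large ball of this half space makes the vorticity
exponentially small near the chosen concentration.

When $d=3$, this smallness spreads over the concentration during an epoch of
regularity, which is a contradiction. When $d\ge4$, such epochs are not available
and smaller concentrations may block the way. We prove that a concentration which
the smallness has reached is guarded by at least \emph{two} smaller ones which it
also reaches. After $O(\log M)$ generations there are more concentrations than
\eqref{weak} allows. Each generation costs a power of $M$, which explains
\eqref{Lambda}.

Section \ref{sec2} collects notation and known results. In Section \ref{sec3} we
prove smoothing estimates up to the boundary and construct the persistent
concentrations. Section \ref{sec4} contains the estimates for the vorticity.
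Theorem \ref{thm2} is proved in Section \ref{sec5}, and Theorem \ref{thm1} and
Corollary \ref{cor} in Section \ref{sec6}.

\section{Preliminaries}\label{sec2}
The letter $N$ denotes large constants depending only on $d$, which may change
from line to line. Numbered constants are fixed. Since $M\ge2$, constants can be
absorbed into powers of $M$. We write $\|\cdot\|_s$ for the norm of $L_s(\W)$, and
\[
\|f\|_{d,\infty}=\sup_{\mu>0}\mu|\{|f|>\mu\}|^{1/d},\qquad
\|f\|_{d,q}^q=d\int_0^\infty\big(\mu|\{|f|>\mu\}|^{1/d}\big)^q\,\frac{d\mu}\mu .
\]
Thus $\|f\|_{d,\infty}\le\|f\|_{d,d}=\|f\|_d$. If $\|f\|_{d,\infty}\le M$, and if
$1\le k<d<k'<\infty$ depend only on $d$, then
\begin{equation}\label{lorentz}
\|f\|_{L_k(F)}\le NM|F|^{\frac1k-\frac1d},\quad
\int_{|f|>\mu}|f|^k\le NM^d\mu^{k-d},\quad
\int_{|f|\le\mu}|f|^{k'}\le NM^d\mu^{k'-d}.
\end{equation}
For $z=(t,x)$ with $x\in\overline\W$, let $\W(x,r)=B(x,r)\cap\W$ and
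$Q(z,r)=(t-r^2,t)\times\W(x,r)$. The sets $\W(x,r)$ are convex and contain a ball
of radius $r/2$, so Sobolev and Poincar\'e inequalities hold on them uniformly.
The distance to the empty set is $\infty$.

By the \emph{reflection} of a vector field on $\R^d_+$ we mean the extension that
is even in the tangential components and odd in the normal one. The Helmholtz
projection $\mathbb P$ of $\R^d_+$ is that of $\R^d$ applied to the reflection.
In both domains it is bounded in $L_s$, $1<s<\infty$, and its kernel is at most
$N|x-y|^{-d}$ off the diagonal.

\subsection{Leray-Hopf and classical solutions}
A \emph{Leray-Hopf weak solution} is a weak solution of \eqref{NS} that is weakly
continuous in $L_2$, lies for a.e. $t$ in the $W^1_2$ closure of the solenoidal
test fields, attains $a$ strongly in $L_2$, and satisfies
$\|u(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2\le\|a\|_2^2$ for all $t$. A solution is
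\emph{classical} on a compact interval $I$ if $u\in C^\infty(I;W^k_2(\W))$ for
every $k$. The following facts are standard; see \cite{Ka,We,Gi,Uk} for i) and
ii), and \cite{Ma} for iii).

\begin{prop}\label{strong}
Let $a\in\mathbb PL_2(\W)$.

i) If $\|a\|_{2d}\le\epsilon_0(d)$, there is a Leray-Hopf solution
$v\in C([0,1];L_2\cap L_{2d})$, classical on $[\delta,1]$ for all $\delta>0$, with
\[
\|v(t)\|_{2d}+t^{1/4}\|v(t)\|_\infty+t^{1/2}\|\nabla v(t)\|_{2d}\le N\|a\|_{2d}.
\]
By scaling, any $a\in L_{2d}$ gives a solution up to time
$(\epsilon_0/\|a\|_{2d})^4$.

ii) If $a\in L_d$, then for some $T>0$ there is a Leray-Hopf solution in
$L_{d+2}((0,T)\times\W)$ which is classical on $[\delta,T]$ for all $\delta>0$.

iii) Two Leray-Hopf solutions with data $a$ coincide if one of them is in
$L_{d+2}((0,T)\times\W)$.
\end{prop}

The vorticity $\omega_{ij}=\partial_ju_i-\partial_iu_j$ of a classical solution
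satisfies
\begin{equation}\label{vort}
|\partial_t\omega-\Delta\omega|\le|u||\nabla\omega|+N|\nabla u||\omega|.
\end{equation}
We use Serrin's interior estimate \cite{Sr} in the following form.

\begin{lemma}\label{serrin}
If $B(x,r)\subset\W$ and $|u|\le1/r$ in $Q((t,x),r)$, then
$|\nabla^ju(t,x)|\le Nr^{-1-j}$ for $j\le3$.
\end{lemma}
\begin{proof}
Take $r=1$ and a cut-off function $\chi$. Let $v$ be the heat potential of
$-\Div(\chi u\otimes u)$. A local bound for $u$ in $L^t_\infty C^\alpha_x$ (in
$L_\infty$ if $\alpha=0$) gives one for $v$ in $L^t_\infty C^{\alpha+4/5}_x$. The
curl of the bounded field $u-v$ is caloric where $\chi=1$, so its derivatives are
bounded in a smaller cylinder. Since $\Delta u_i=\partial_j\omega_{ij}$, Schauder
estimates bound $u$ locally in $L^t_\infty C^{\alpha+4/5}_x$. Four such steps
prove the lemma.
\end{proof}

\subsection{The Stokes system}
Throughout the paper,
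\[
m=\frac{d+2}{d+1},\qquad \gamma=\frac1{d+2},\qquad s_0=d(d+2),\qquad
k_0=\frac{d(d+2)}{2d+2}.
\]
Note that $k_0$ is dual to the Sobolev exponent of $m$, and $3/2\le k_0<d$. Consider
\begin{equation}\label{stokes}
\partial_tv-\Delta v+\nabla\pi=f,\quad\Div v=0,\quad v=0\text{ on }\partial\W.
\end{equation}

\begin{lemma}[\cite{GS,Uk}]\label{maxreg}
Let $1<s<\infty$. The solution of \eqref{stokes} in $(0,1)\times\W$ with $v(0)=0$
satisfies
$\|(\partial_tv,\nabla^2v,\nabla\pi)\|_{L^t_mL^x_s}\le N(d,s)\|f\|_{L^t_mL^x_s}$,
and the solution operators for different $s$ are consistent. If instead $f=0$ and
$v(0)\in\mathbb PL_2$, then
$t^{1/2}\|\nabla v(t)\|_2+t\|(\nabla^2v,\nabla\pi)(t)\|_2\le N\|v(0)\|_2$.
\end{lemma}

The next lemma is Seregin's local estimate \cite{Se00,Se09}, in the form used in
\cite[Lemma 4.4]{DW}. It is combined with its interior counterpart by a covering,
so that the center is arbitrary.

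\begin{lemma}\label{local}
Let $m\le s<\infty$ and $0<\rho<\rho'\le1$. If $(v,\pi)$ solves \eqref{stokes} in
$Q(z,\rho')$, then
\[
\|(v,\nabla v,\nabla^2v,\partial_tv,\nabla\pi)\|_{L^t_mL^x_s(Q(z,\rho))}\le
N'\Big(\|f\|_{L^t_mL^x_s(Q(z,\rho'))}+\|(v,\nabla v,\nabla\pi)\|_{L_m(Q(z,\rho'))}\Big),
\]
where $N'=N'(d,s,\rho,\rho')$.
\end{lemma}

Since $2/m+d/s_0<2$, for $s=s_0$ the left-hand side controls
$\|v\|_{L_\infty(Q(z,\rho))}$.

\subsection{Scale invariant quantities}
For $z_0=(t_0,x_0)$ define
\begin{align*}
E(r,z_0)&=r^{1-d/2}\Big(\sup_{t_0-r^2<t<t_0}\int_{\W(x_0,r)}|u|^2\,dx
+\int_{Q(z_0,r)}|\nabla u|^2\,dz\Big)^{1/2},\\
D(r,z_0)&=r^{2-d}\|\nabla p\|_{L_m(Q(z_0,r))},\qquad Y=E+D.
\end{align*}
These are invariant under \eqref{scaling}. We omit the center when it is clear.
If $Q(z',r')\subset Q(z,r)$, then $Y(r',z')\le(r/r')^{d-2}Y(r,z)$, and likewise
for $E$.

\section{Interior and boundary smoothing}\label{sec3}
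In this section $u$ is a classical solution satisfying \eqref{weak} on the time
intervals involved. We proceed in three steps, keeping all constants polynomial
in $M$.

\subsection{Step 1}
We first prove an $\epsilon$-regularity criterion. It is a version of the
criteria in \cite{DW} with a polynomial threshold; for $\R^d$ compare \cite{Pa22}.

\begin{lemma}\label{decay}
Let $0<r\le1/4$. If $E(1)\le1$, then
\begin{equation}\label{Ddecay}
D(r)\le Nr^{1+\gamma}Y(1)+Nr^{2-d}E(1)^2.
\end{equation}
If $Y(1)\le\eta\le1$, then for some $\theta=\theta(d)>0$,
\begin{equation}\label{Ydecay}
Y(r)\le Nr\eta+Nr^{-d}M\eta^{1+\theta}.
\end{equation}
\end{lemma}
\begin{proof}
Let $z_0=(0,x_0)$. The Sobolev inequality gives
$\|u\|_{L_{2+4/d}(Q(1))}\le NE(1)$, and hence
$\|u\cdot\nabla u\|_{L_m(Q(1))}\le NE(1)^2$. Let $(u_1,p_1)$ solve \eqref{stokes}
in $(-1,0)\times\W$ with $f=-1_{Q(1)}u\cdot\nabla u$ and zero initial data. By
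Lemma \ref{maxreg},
\begin{equation}\label{u1}
\sup_t\|u_1(t)\|_m+\|\nabla u_1\|_{L_m}+\|\nabla p_1\|_{L_m}\le NE(1)^2.
\end{equation}
Lemma \ref{local} applies to $(u_2,p_2)=(u-u_1,p-p_1)$ with $f=0$, and gives
\begin{equation}\label{u2}
\|u_2\|_{L_\infty(Q(1/2))}+\|\nabla p_2\|_{L^t_mL^x_{s_0}(Q(1/2))}\le NY(1).
\end{equation}
By H\"older's inequality,
\begin{equation}\label{p2}
\|\nabla p_2\|_{L_m(Q(\rho))}\le N\rho^{d-1+\gamma}Y(1),\quad\rho\le1/2.
\end{equation}
This and \eqref{u1} prove \eqref{Ddecay}.

Now let $Y(1)\le\eta\le1$. Writing $[p]$ for the mean over $\W(x_0,2r)$, we have
from the local energy identity
\[
E(r)^2\le Nr^{-d}\int_{Q(2r)}|u|^2+Nr^{1-d}\int_{Q(2r)}\big(|u|^3+|p-[p]||u|\big).
\]
On $Q(1/2)$, the field $u_1=u-u_2$ has norm at most $N\eta^2$ in $L_1$ and at most
$N\eta$ in $L_{2+4/d}$. Interpolating, and using \eqref{u2},
\[
\int_{Q(2r)}|u|^2\le Nr^{d+2}\eta^2+N\eta^{2+\theta}.
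\]
Interpolation between $L_2$ and \eqref{lorentz} gives
$\|u(t)\|_{L_k(\W(x_0,1))}\le NM\eta^\theta$ for $k=d/2$ and $k=k_0$, after
decreasing $\theta$. We use $\int|u|^3\le\|u\|^2_{L_{2d/(d-2)}}\|u\|_{L_{d/2}}$,
and the Sobolev-Poincar\'e inequality for $p_1$, to get
\[
\int_{Q(2r)}\big(|u|^3+|p_1-[p_1]||u|\big)\le NM\eta^{2+\theta}.
\]
Since $s_0>d$, \eqref{u2} bounds $p_2-[p_2]$ in $L^t_mL^x_\infty$ by $N\eta$. With
\eqref{u1}, \eqref{p2}, and the Poincar\'e inequality we obtain
\[
\int_{Q(2r)}|p_2-[p_2]||u_1|\le N\eta^3,\qquad
\int_{Q(2r)}|p_2-[p_2]||u_2|\le Nr^{d+1+\gamma}\eta^2.
\]
Together with \eqref{Ddecay}, these estimates give \eqref{Ydecay} with a smaller
$\theta$.
\end{proof}

\begin{prop}\label{epsreg}
There is $N_1$ such that $Y(r,z_0)\le M^{-N_1}$ implies
$r|u(z_0)|\le NY(r,z_0)$.
\end{prop}
\begin{proof}
We first observe that, for any $z$ and $\rho$,
\begin{equation}\label{linear}
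|u|\le2/\rho\ \text{ in }Q(z,\rho)\quad\Longrightarrow\quad
\rho|u(z)|\le NY(\rho,z).
\end{equation}
Indeed, take $\rho=1$ and apply Lemma \ref{local} with $f=-u\cdot\nabla u$, so that
$|f|\le2|\nabla u|$. Start with $s=m$. At each application the Sobolev inequality
improves the spatial exponent of $\nabla u$ on a smaller cylinder, and $s_0$ is
reached in finitely many steps.

Now take $r=1$ and put $\eta=2^{d-2}M^{-N_1}$. Fix $r_0=r_0(d)$ so that the first
term in \eqref{Ydecay} is at most $\eta/2$ for $r=r_0$. If $N_1$ is large, so is
the second. Hence $Y(\rho,z)\le\eta$ implies $Y(r_0\rho,z)\le\eta$. For
$z\in\overline{Q(z_0,1/2)}$ we have $Y(1/2,z)\le\eta$, and iteration gives
$Y(\rho,z)\le N\eta$ for all $\rho\le1/2$.

We finish with Schoen's point selection, as in \cite{DD}. Let
$\sigma\in[0,1/2]$ maximize $(1/2-\sigma)\sup_{Q(z_0,\sigma)}|u|$, and let the
supremum be attained at $z\in\overline{Q(z_0,\sigma)}$. Suppose the maximum is at
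least $2$. Then $\rho=1/|u(z)|\le(1/2-\sigma)/2$, and $|u|\le2/\rho$ in
$Q(z,\rho)\subset Q(z_0,\sigma+\rho)$. By \eqref{linear}, $1\le N\eta$, which is
false for large $N_1$. So the maximum is less than $2$, and $|u|\le8$ in
$Q(z_0,1/4)$. It remains to apply \eqref{linear} with $\rho=1/4$.
\end{proof}

\subsection{Step 2}
Next we show that smallness at a single time suffices. We use the splitting of
Calder\'on \cite{Ca}.

\begin{lemma}\label{split}
Let $u$ be defined on $[0,1]$, let $0<\epsilon\le\epsilon_1(d)$, and put
$\Gamma=M/\epsilon$. Then $u=v+w$, where
\begin{gather}
\|v(t)\|_{2d}+t^{1/4}\|v(t)\|_\infty+t^{1/2}\|\nabla v(t)\|_{2d}\le N\epsilon,
\label{vbd}\\
\sup_t\|w(t)\|_2^2+\int_0^1\|\nabla w\|_2^2\,dt\le\Gamma^N,\label{wbd}
\end{gather}
and, for all $x_0\in\W$ and $L\ge4$,
\begin{equation}\label{wloc}
\sup_t\int_{\W(x_0,1)}|w|^2+\int_0^1\!\!\int_{\W(x_0,1)}|\nabla w|^2
\le N\int_{\W(x_0,L)}|u(0)|^2+\Gamma^NL^{-1/2}.
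\end{equation}
Moreover, $D(1/2,(1,x_0))\le M^N$.
\end{lemma}
\begin{proof}
Let $b=u(0)1_{\{|u(0)|>\epsilon^2/M\}}$. By \eqref{lorentz},
$\|u(0)-b\|_{2d}\le N\epsilon$ and $\|b\|_1+\|b\|_2\le\Gamma^N$. Let $v$ be the
solution in Proposition \ref{strong} i) with data $\mathbb P(u(0)-b)$. Then
\eqref{vbd} holds, and $w=u-v$ solves \eqref{stokes} with $w(0)=\mathbb Pb$, some
pressure $\pi$, and force $f_1+f_2$, where
\[
f_1=-w\cdot\nabla w,\qquad f_2=-v\cdot\nabla w-w\cdot\nabla v.
\]
The energy identity gives
$\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2\le\|v\|_\infty^2\|w\|_2^2$, and \eqref{wbd}
follows. Consequently
\begin{equation}\label{f12}
\|f_1\|_{L_m}+\|f_2\|_{L^t_mL^x_{2d/(d+1)}}\le\Gamma^N.
\end{equation}

Write $B=\W(x_0,L)$. For $k=d/2$ and $k=k_0$ we claim that
\begin{equation}\label{wk}
\|w(t)\|_{L_k(B)}\le\Gamma^NL^{1/2}.
\end{equation}
If $k\le2$, this is H\"older's inequality, since then $d(1/k-1/2)\le1/2$. If $k>2$,
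use $|w|^k\le|w|^2$ where $|w|\le1$. The remaining set has measure at most
$\Gamma^N$, and there we bound $u$ by \eqref{lorentz} and $v$ by \eqref{vbd}.

Split $\pi=\pi_0+\pi_1+\pi_2$ into the Stokes pressures generated by $w(0)$, $f_1$,
and $f_2$, and let $[\,\cdot\,]$ be the mean over $B$. By Lemma \ref{maxreg},
\eqref{f12}, and the Sobolev-Poincar\'e inequality,
\begin{equation}\label{pi12}
\|\pi_1-[\pi_1]\|_{L^t_mL^x_{k_0/(k_0-1)}((0,1)\times B)}\le\Gamma^N,\quad
\|\pi_2-[\pi_2]\|_{L^t_mL^x_2((0,1)\times B)}\le\Gamma^NL^{1/2}.
\end{equation}
In $\R^d$ we have $\pi_0=0$. In $\R^d_+$, let $W=(W',W_d)$ be the Stokes flow with
data $w(0)$. Then $\pi_0$ is harmonic, $\nabla\pi_0\in L_2$, and
$\partial_d\pi_0=\partial_d^2W_d=-\Div'\partial_dW'$ on $\{x_d=0\}$. The tangential
Fourier transform shows that, for a suitable additive constant,
\[
\sup_{x_d>0}\|\pi_0(t,\cdot,x_d)\|_{L_2(\R^{d-1})}
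\le\|\partial_dW'(t,\cdot,0)\|_{L_2(\R^{d-1})}
\le N\|\nabla W\|_2^{1/2}\|\nabla^2W\|_2^{1/2}.
\]
By Lemma \ref{maxreg} we conclude that
\begin{equation}\label{pi0}
\|\pi_0(t)-[\pi_0]\|_{L_2(B)}\le\Gamma^NL^{1/2}t^{-3/4}.
\end{equation}

Let $0\le\phi\le1$ be supported in $B(x_0,L/2)$ and equal to $1$ in $B(x_0,L/4)$,
with $|\nabla\phi|+|\Delta\phi|\le N/L$. Test the equation for $w$ with $w\phi$,
and integrate by parts in the term containing $\nabla v$. This gives
\[
\frac d{dt}\int|w|^2\phi+\int|\nabla w|^2\phi\le\|v\|_\infty^2\int|w|^2\phi
+\frac NL\int_B\big((1+|v|)|w|^2+|w|^3+|\pi-[\pi]||w|\big).
\]
Since $\int_B|w|^3\le N\|\nabla w\|_2^2\|w\|_{L_{d/2}(B)}$, the estimates
\eqref{vbd}, \eqref{wbd}, and \eqref{wk}--\eqref{pi0} show that the time integral
of the last term is at most $\Gamma^NL^{-1/2}$. The kernel bound for $\mathbb P$
gives
\[
\int|\mathbb Pb|^2\phi\le2\int_B|b|^2+NL^{-d}\|b\|_1^2.
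\]
Gronwall's inequality now proves \eqref{wloc}.

For the last assertion take $\epsilon=\epsilon_1$. Let $\zeta(t)$ vanish for
$t\le1/2$ and equal $1$ for $t\ge3/4$. The pair $(\zeta u,\zeta p)$ solves
\eqref{stokes} with zero data and force
\[
(\zeta'v-\zeta v\cdot\nabla v)+\zeta'w+\zeta f_2+\zeta f_1.
\]
The four terms are bounded by $M^N$ in $L^t_mL^x_s$ with $s=2d$, $2$, $2d/(d+1)$,
and $m$, respectively. All these exponents are at least $m$, so Lemma \ref{maxreg}
gives the claim.
\end{proof}

\begin{prop}\label{smooth}
There is $N_2$ such that, if $u$ is defined on $[t-r^2,t]$, $x\in\W$, and
\[
\int_{\W(x,M^{N_2}r)}|u(t-r^2,y)|^2\,dy\le M^{-N_2}r^{d-2},
\]
then $|u(t,x)|\le1/(Mr)$.
\end{prop}
\begin{proof}
We may take $t=r=1$. Let $z_0=(1,x)$, and let $\epsilon$ be a negative power of
$M$. If $N_2$ is large enough in terms of that power, \eqref{vbd} and \eqref{wloc}
with $L=M^{N_2}$ give $E(1/2)\le N\epsilon$. Also $D(1/2)\le M^N$, with $N$
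independent of $\epsilon$. By \eqref{Ddecay}, rescaled,
\[
Y(\rho)\le M^N\rho^{1+\gamma}+N\rho^{2-d}\epsilon,\quad\rho\le1/8.
\]
Given $N'\ge N_1$, choose first $\rho$ and then $\epsilon$ as negative powers of
$M$ so that $Y(\rho)\le\rho M^{-N'}$. Proposition \ref{epsreg} gives
$|u(z_0)|\le NM^{-N'}$, which is at most $1/M$ for large $N'$.
\end{proof}

\subsection{Step 3}
We now find a time interval during which no concentration disappears.

\begin{prop}\label{sites}
There is $N_3$ such that the following holds with $P=M^{N_3}$. If $u$ is defined on
$I=[t_1-2r^2,t_1]$, then there are an interval
$J=(\alpha,\alpha+r^2/P]\subset[t_1-r^2,t_1]$ and a set $X\subset\W$ of at most $P$
points such that
\begin{gather}
|u(t,y)|\le1/r\quad\text{if }\alpha<t\le t_1\text{ and }\dist(y,X)\ge Pr,
\label{Xa}\\
\int_{\W(x,Pr)}|u(t,y)|^2\,dy\ge r^{d-2}/P\quad\text{if }t\in J\text{ and }x\in X.
\label{Xb}
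\end{gather}
\end{prop}
\begin{proof}
Take $I=[0,2]$, put $L=M^{N_2}$, and let
$\Sigma=\{(t,y)\in[1,2]\times\W:|u(t,y)|>1\}$. If $(t,y)\in\Sigma$, Proposition
\ref{smooth} with radius $\sqrt t$ gives $\int_{\W(y,2L)}|u(0)|^2>1/L$. At least
$1/(2L)$ of this integral comes from the set $\{|u(0)|>\mu\}$, where
$\mu^2|B(0,2L)|=1/(2L)$. By \eqref{lorentz}, every $4L$-separated subset of the
spatial projection of $\Sigma$ has at most $M^N$ points. Let $X'$ be a maximal
one, and for $x\in X'$ let
\[
\tau(x)=\sup\{t:(t,y)\in\Sigma\text{ for some }y\in B(x,4L)\}.
\]
Put $h=1/(2\#X'+2)\ge M^{-N}$. Some interval $(\alpha,\alpha+2h)\subset[1,2]$
contains none of the times $\tau(x)$. Define
$X=\{x\in X':\tau(x)\ge\alpha+2h\}$.

If $(t,y)\in\Sigma$ and $t>\alpha$, then $|y-x|<4L$ for some $x\in X'$ with
$\tau(x)>\alpha$, and so $x\in X$. This proves \eqref{Xa} when $P\ge4L$.

If $x\in X$, there is $(t,y)\in\Sigma$ with $|y-x|<4L$ and $t>\alpha+3h/2$. For
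$s\in(\alpha,\alpha+h]$ we have $h/2<t-s<1$. Apply Proposition \ref{smooth} on
$[s,t]$, with $M$ replaced by $M'=\max\{M,\sqrt{2/h}\}$. Since
$|u(t,y)|>1\ge1/(M'\sqrt{t-s})$, we obtain
\[
\int_{\W(y,M'^{N_2})}|u(s)|^2>M'^{-N_2}(h/2)^{(d-2)/2}.
\]
As $M'\le M^N$, this proves \eqref{Xb} for large $N_3$.
\end{proof}

\section{Estimates for the vorticity}\label{sec4}
Let $\cL=\partial_t+\Delta$. Let $Z$ be a smooth vector-valued function with
compact support in space, let $g$ be a smooth weight, and put
\[
F=\partial_tg-\Delta g-|\nabla g|^2,\qquad
\cF(t)=\int\big(|\nabla Z|^2+\tfrac12F|Z|^2\big)e^g\,dx.
\]
The general Carleman inequality \cite[Lemma 4.1]{Tao}, which goes back to
\cite{ESS} and holds in every dimension, states that
\[
\cF'\ge\int\big(\tfrac12(\cL F)|Z|^2+2\nabla^2g(\nabla Z,\nabla Z)
-\tfrac12|\cL Z|^2\big)e^g\,dx.
\]
If $\nabla^2g=-2\kappa(t)I$ and $\vartheta(t)>0$, it follows that
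\begin{equation}\label{carl}
(\vartheta\cF)'\ge\int\Big(\tfrac12(\vartheta\cL F+\vartheta'F)|Z|^2
+(\vartheta'-4\kappa\vartheta)|\nabla Z|^2-\tfrac12\vartheta|\cL Z|^2\Big)e^g\,dx.
\end{equation}

Our first application is a quantitative substitute for the half-space backward
uniqueness theorem of \cite{ESS}. What matters is that the width of the excluded
layer does not depend on $R$.

\begin{lemma}\label{BU}
There is $N_4$ with the following property. Let $V\ge2$, $2/V\le T\le1$, and
$R\ge N_4V^2$. Suppose $W$ is smooth on $[-T,0]\times\overline{B(0,R)}$ and
\[
|\partial_tW-\Delta W|\le|\nabla W|+V|W|,\quad
|W|+|\nabla W|+|\partial_tW|\le V,\quad|W(0,\cdot)|\le e^{-R^2}.
\]
Then $|W|\le e^{-R}$ on $[-T+1/V,0]\times B(0,R-N_4V)$.
\end{lemma}
\begin{proof}
Reverse time, so that $t\in[0,T]$. Let $Z=\chi W$, where $\chi$ is a cut-off
function supported in $B(0,R-1)$ and equal to $1$ in $B(0,R-2)$. With $S$ the shell
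between these balls,
\[
\tfrac12|\cL Z|^2\le\tfrac32|\nabla Z|^2+\tfrac32V^2|Z|^2+NV^21_S.
\]
Choose
\[
g=\kappa(t)\psi(x),\quad\psi=R^2-|x|^2,\quad
\kappa=\tfrac14(e^{-6t}-e^{-6T}),\quad\vartheta=e^{3t}.
\]
Then $F=\kappa'\psi+2d\kappa-4\kappa^2|x|^2$ and
\[
\cL F+3F=(\kappa''+3\kappa')\psi+4\kappa(-2\kappa'-3\kappa)|x|^2+2d\kappa(3-4\kappa).
\]
The last two terms are nonnegative, and the first is at least $\frac92e^{-6}R$ on
the support of $\chi$. Also $\vartheta'-4\kappa\vartheta\ge2\vartheta$. Since
$R\ge N_4V^2$, integration of \eqref{carl} gives, for large $N_4$,
\[
\int_0^T\!\!\int|Z|^2e^g\le NV^2\int_0^T\!\!\int_Se^g+e^{3T}\cF(T)-\cF(0).
\]
On $S$ we have $g\le R$. At $t=T$ we have $g=0$ and $F\le0$. At $t=0$ we have
$g\le R^2/4$, $|F|\le NR^2$, and $|Z|\le e^{-R^2}$. Hence the right-hand side is at
most $e^{NR}$, with $N$ independent of $N_4$.

On $G=[0,T-1/V]\times B(0,R-N_4V)$ we have $\kappa\ge e^{-6}/V$ and
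$\psi\ge N_4VR$. Therefore $\int_G|W|^2\le\exp(NR-e^{-6}N_4R)$. The Lipschitz bound
gives $\sup_G|W|^{d+3}\le NV^{2d+2}\int_G|W|^2$, and the lemma follows for large
$N_4$.
\end{proof}

The second application is a two-sphere one-cylinder inequality of the type in
\cite{EFV}; compare also \cite[Proposition 4.3]{Tao}. We need the loss in the
exponent to be independent of the radius.

\begin{lemma}\label{UC}
There is $A=A(d)\ge4$ with the following property. Suppose $W$ is smooth on
$[-1,0]\times\overline{B(0,A\rho)}$ and
\[
|\partial_tW-\Delta W|\le|W|+|\nabla W|\le1.
\]
If $\lambda\ge A(A^2+\rho^2)$ and $|W(0,\cdot)|\le e^{-\lambda}$ in $B(0,\rho)$,
then $|W(0,\cdot)|\le e^{-\lambda/A^2}$ in $B(0,2\rho)$.
\end{lemma}
\begin{proof}
Let $R=(\lambda/A)^{1/2}\ge\max\{A,\rho\}$. The parabolic dilation by the factor
$\rho/R\le1$ preserves the inequalities for $W$, so we may assume $\rho=R$. Use
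$s=s_1-t\in[s_1,1]$ as the time variable, where $s_1\le1/8$. Let $Z=\chi W$, with
$\chi$ supported in $B(0,AR)$ and equal to $1$ in $B(0,AR-1)$. For $\nu=N'R^2$,
choose
\[
g=-\frac d2\log s-\frac{|x|^2}{4s}+\nu\int_s^1e^{-3\sigma}\frac{d\sigma}\sigma,
\qquad\vartheta=se^{2s}.
\]
We fix $N'$ large, then $s_1$ small, then $A$ large, all depending only on $d$.
Here $\kappa=1/(4s)$ and $F=-\nu e^{-3s}/s$, so that
\[
\vartheta\cL F+\vartheta'F=\nu e^{-s}\ge e^{-3}\nu\vartheta,\qquad
\vartheta'-4\kappa\vartheta=2\vartheta.
\]
As in the previous proof, \eqref{carl} gives
\[
\int_{s_1}^1\!\int\vartheta|Z|^2e^g\le N\int_{s_1}^1\!\int_{|x|\ge AR-1}e^g
+N\int e^{g(1)}+\nu\int|Z(s_1)|^2e^{g(s_1)}.
\]
Note that $e^g\le s^{-d/2-\nu}e^{-|x|^2/(4s)}$ and $s^{-\nu}\le e^{\nu/s}$. Thus the
first two terms are at most $N$ if $(A-1)^2\ge8N'$. The third is at most
$N\nu s_1^{-\nu}(e^{-2AR^2}+e^{-R^2/(8s_1)})$. This is at most $N\nu$ if
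$N'\log(1/s_1)\le\min\{2A,1/(8s_1)\}$.

On $[1/4,1/2]\times B(0,3R)$ we have $g\ge\nu e^{-3}\log2-9R^2\ge2R^2$. Hence there
is $s\in[1/4,1/2]$ with $\int_{B(0,3R)}|W(s)|^2\le Ne^{-R^2}$. In the original time
variable, $e^{-3t}|W|^2$ is a bounded subsolution of the heat equation. For
$|x|<2R$, apply the comparison principle in $B(x,R)$ between $t=s_1-s$ and $t=0$.
The initial values contribute at most $Ne^{-R^2}$ and the lateral values at most
$Ne^{-R^2/N}$. So $|W(0,x)|\le Ne^{-R^2/N}$, with $N$ independent of $A$. For large
$A$ this is at most $e^{-R^2/A}=e^{-\lambda/A^2}$.
\end{proof}

Finally, a concentration of velocity needs vorticity away from the boundary and
from any one point.

\begin{lemma}\label{thin}
Let $v\in\bigcap_kW^k_2(\W)$ be divergence-free and vanish on $\partial\W$. Let
$\omega$ be its vorticity, and suppose $\|v\|_{d,\infty}\le M$. Let $x\in\W$,
$x'\in\R^d$, $L\ge2$, and $0<\ell\le L^{-d}$. If $|\omega(z)|\le\ell$ for all
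$z\in\W(x,2L)$ with $\dist(z,\partial\W\cup\{x'\})\ge\ell$, then
\[
\|v\|_{L_2(\W(x,1))}\le NM\big(L^{-1}+(\ell L^d)^{1/6}\big).
\]
\end{lemma}
\begin{proof}
We treat $\R^d_+$. In $\R^d$, omit the reflection and the function $\chi_1$ below.
Let $\varphi\in C_0^\infty(\W(x,1))$ be a vector field with $\|\varphi\|_2=1$. Let
$\psi$ be the Newtonian potential of its reflection, and put
$\Psi_{ij}=\partial_j\psi_i-\partial_i\psi_j$. Then
\[
\varphi_i=-\partial_j\Psi_{ij}-\partial_i\Div\psi,\qquad
\|\nabla\Psi\|_2\le N,\qquad\Psi_{id}=0\ \text{ on }\partial\W.
\]
Also $|\Psi|+|z-x||\nabla\Psi|\le N|z-x|^{1-d}$ for $z\in\W\setminus B(x,2)$.

Take standard cut-off functions as follows: $\chi_0$ passes from $1$ to $0$ in
$L\le|z-x|\le2L$, $\chi_1(z_d)$ from $0$ to $1$ in $\ell\le z_d\le2\ell$, and
$\chi_2$ from $0$ to $1$ in $\ell\le|z-x'|\le2\ell$. With
$\chi=\chi_0\chi_1\chi_2$, and since $v$ is orthogonal to gradients,
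\[
\int v\cdot\varphi=\frac12\int\chi\Psi_{ij}\omega_{ij}
-\int v_i\partial_j\big((1-\chi_0)\Psi_{ij}\big)
-\int v_i\partial_j\big(\chi_0(1-\chi_1\chi_2)\Psi_{ij}\big).
\]
The first term is at most $N\ell L$. The second is at most $NM/L$, by
\eqref{lorentz} on dyadic shells. In the third, the factor multiplying $v_i$ is
supported in a set of measure at most $N\ell L^d$ and is bounded by
\[
N\Big(|\nabla\Psi|+\frac{|\Psi|}{|z-x|}+\frac{|\Psi|}{|z-x'|}
+\frac{|\Psi_{id}|}{z_d}\Big).
\]
By Hardy's inequalities its $L_2$ norm is at most $N$. So by \eqref{lorentz} the
third term is at most $NM(\ell L^d)^{1/2-1/d}$. Since $1/2-1/d\ge1/6$, the lemma
follows.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec5}
The main point is a regularity criterion involving one level set at the final
time. For a criterion of a similar form in $\R^3$, without an explicit
threshold, see \cite{CWY}.

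\begin{prop}\label{gap}
There is $N_5$ with the following property. Let $\epsilon=\exp(-M^{N_5})$ if $d=3$,
and $\epsilon=\exp(-M^{N_5\log M})$ if $d\ge4$. Suppose $u$ is a classical solution
on $[t_1-2r^2,t_1]$ satisfying \eqref{weak}, and
\begin{equation}\label{level}
|\{x\in\W:|u(t_1,x)|>\epsilon/r\}|\le(\epsilon r)^d.
\end{equation}
Then $\|u(t_1)\|_\infty\le1/r$.
\end{prop}
\begin{proof}
We may assume that the interval is $[0,2]$. Suppose $\|u(2)\|_\infty>1$.
Proposition \ref{sites} gives $J_0=(\alpha,\alpha+1/P]$ and $X_0$, and $X_0$ is
nonempty by \eqref{Xa}. For an interval $J$, let $J'$ denote its closed right half.
We shall choose parameters $V,P_1,L,1/\ell,1/\beta$ in this order, each bounded by
$P^N$. A last parameter $R$ is chosen at the end. The proof has four steps.

\smallskip
\textsl{Step 1. The highest concentration.}
Let $x_0\in X_0$ have the largest $d$-th coordinate, and let
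$H=\{y:y_d>x_{0,d}+P+1\}$. The unit neighborhood of $H$ lies in $\W$, and
$|u|\le1$ there for $\alpha<t\le2$. Apply Lemma \ref{serrin} with radius
$(4P)^{-1/2}$, and recall \eqref{vort}. With $V=NP^2\ge4P$, we have on
$[\alpha+1/(4P),2]\times H$
\[
|\partial_t\omega-\Delta\omega|\le|\nabla\omega|+V|\omega|,\qquad
|\omega|+|\nabla\omega|+|\partial_t\omega|+|\nabla u|+|\nabla^2u|\le V.
\]
By \eqref{level}, each point of $H$ is within $N\epsilon$ of a point of $H$ where
$|u(2)|\le\epsilon$. Hence $|u(2)|\le NV\epsilon$ in $H$, and by interpolation
$|\omega(2)|\le NV\epsilon^{1/2}$ in $H$. Suppose that
\begin{equation}\label{Rcond}
R\ge NV^2\quad\text{and}\quad\epsilon\le e^{-4R^2}.
\end{equation}
Then Lemma \ref{BU} applies in the ball $B(x_0+(P+2+R)e_d,R)$. With
$y_0=x_0+(P+3+N_4V)e_d$, it gives
\begin{equation}\label{start}
|\omega|\le e^{-R}\quad\text{in }J_0'\times B(y_0,1).
\end{equation}
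Put $P_1=P+3+N_4V+8AP$. This number does not depend on $R$.

\smallskip
\textsl{Step 2. The finer scales.}
Apply Lemma \ref{thin} after rescaling the radius $Pr$ to $1$. Since $M\le P$, we
find $L\ge P_1+1$ and $\ell\le1/4$, with $L,1/\ell\le P^N$, such that the following
holds. Whenever the inequality in \eqref{Xb} holds for some $t,x,r$, and
$x'\in\R^d$ is arbitrary, there is a point $z$ with
\begin{equation}\label{target}
z\in\W(x,Lr),\qquad\dist(z,\partial\W\cup\{x'\})\ge\ell r,\qquad
r^2|\omega(t,z)|>\ell.
\end{equation}

Let $\beta$ be a negative power of $P$. It will be subject to finitely many
conditions of the form $\beta\le P^{-N}$. Put $r_j=\beta^j$. Let $n=1$ if $d=3$,
and otherwise let $n$ be the least integer with $2^n>P$. For $j=1,\dots,n$ in turn,
choose an interval $I_j\subset J_{j-1}'$ of length $2r_j^2$, and let $J_j$ and $X_j$
be given by Proposition \ref{sites} on $I_j$.

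When $d=3$ we can arrange that $X_1=\emptyset$. Indeed, Lemma \ref{split} with its
parameter equal to $\epsilon_1$, rescaled to $[0,2]$, gives $u=v+w$ with $|v|\le N$
on $[1,2]$ and $\int_0^2\|\nabla w\|_2^2\le M^N$. By the pigeonhole principle we can
choose $I_1$ with $\int_{I_1}\|\nabla w\|_2^2\le P^N\beta^2$. If $x\in X_1$ and
$t\in J_1$, then \eqref{Xb} and the Sobolev inequality give
\[
(\beta/P)^{1/2}\le NP\beta\|\nabla w(t)\|_2+N(P\beta)^{3/2}.
\]
For small $\beta$ it follows that $\int_{J_1}\|\nabla w\|_2^2\ge\beta/(NP^4)$, which
contradicts the choice of $I_1$.

Fix $t_*\in J_n'$. Then $t_*\in J_j'$ for every $j$. From now on $\omega$ is
evaluated at $t_*$ unless a time is shown.

\smallskip
\textsl{Step 3. Propagation along curves.}
Let $1\le j\le n$ and $\lambda_*=\beta^{-2n-5}$. Suppose that $\rho\le1/\beta$,
that $B(y,A\rho)\subset\W$ is at distance at least $2Pr_j$ from
$X_j\cup\partial\W$, and that $\lambda\ge\lambda_*$. We claim that
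\begin{equation}\label{three}
|\omega|\le e^{-\lambda}\text{ in }B(y,\rho)\quad\Longrightarrow\quad
|\omega|\le e^{-\lambda/A^3}\text{ in }B(y,2\rho).
\end{equation}
Indeed, put $\sigma=\beta r_j$ and $W(t,x)=\sigma^2\omega(t_*+\sigma^2t,y+\sigma x)$.
By \eqref{Xa}, Lemma \ref{serrin} with radius $r_j(4P)^{-1/2}$, and \eqref{vort},
$W$ satisfies the differential inequalities of Lemma \ref{UC}, with radius
$\rho/\sigma\le\beta^{-n-2}$. For small $\beta$ we have
$\lambda_*\ge A(A^2+\beta^{-2n-4})$ and
$\sigma^{-2}e^{-\lambda/A^2}\le e^{-\lambda/A^3}$. This proves \eqref{three}.

Given a $1$-Lipschitz function $\delta$, call a point $y$ \emph{$\lambda$-quiet} if
$|\omega|\le e^{-\lambda}$ in $B(y,\delta(y)/(4A))$. Let $\mathcal C\subset\W$ be a
polygonal curve along which
\begin{equation}\label{curve}
8Pr_j\le\delta\le1/\beta,\qquad\dist(\cdot,X_j\cup\partial\W)\ge\delta/2,\qquad
\int_{\mathcal C}\frac{ds}\delta\le N\log\frac1\beta.
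\end{equation}
Suppose $y\in\mathcal C$ is $\lambda$-quiet and $\lambda\ge\lambda_*$. By
\eqref{three}, every $y'$ with $|y'-y|\le\delta(y)/(8A)$ is $\lambda/A^3$-quiet.
The curve is traversed in at most $N\log(1/\beta)$ such moves. So, if its first
point is $\lambda$-quiet, its last point is $\beta^N\lambda$-quiet, provided that
$\beta^N\lambda\ge\lambda_*$.

\smallskip
\textsl{Step 4. Branching.}
Call $x\in X_j$ \emph{$\lambda$-exposed} if $|\omega|\le e^{-\lambda}$ in some ball
$B(y,r_j)\subset\W$ with $|y-x|\le P_1r_j$. By \eqref{start}, $x_0$ is $R$-exposed.

\textit{Claim.} There is $N_6$ with the following property. Let $j<n$, let
$x\in X_j$ be $\lambda$-exposed, and suppose $\beta^{N_6}\lambda\ge\lambda_*$. Let
$L\le L'\le11L$ and $|x'-x|\le L'r_j$. Then there is a $\beta^{N_6}\lambda$-exposed
point $x''\in X_{j+1}$ with
\begin{equation}\label{child}
|x''-x|\le11L'r_j,\qquad|x''-x'|\ge\ell r_j/4.
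\end{equation}

To prove this, write $r=r_j$ and $\delta_0=\dist(\cdot,\partial\W\cup\{x'\})$. The
ball exposing $x$ contains a ball $B(y,r/2)$ with $\delta_0(y)\ge r/2$, and
$|y-x|\le Lr$. Put
\[
\delta=\min\{\delta_0,\ r+|\cdot-y|\}.
\]
Then $y$ is $\lambda$-quiet. Let $z$ be given by \eqref{target} at time $t_*$.

We join $y$ to $z$ as follows. For $\xi\in\{y,z\}$, one of the two orthogonal unit
vectors $(e_d\pm e_1)/\sqrt2$, call it $e$, makes an angle of at least $\pi/4$ with
$x'-\xi$. Hence $\delta_0(\xi+se)\ge\max\{s,\ell r\}/2$ for $s\ge0$. Follow these
two rays up to $s=6L'r$, and join their endpoints by a segment. This segment lies
at least $2L'r$ above $x'$ and above $\partial\W$. The resulting curve
$\mathcal C$ lies within $7L'r$ of $x$, and along it
\[
\frac{\ell r}2\le\delta\le8L'r,\qquad
\int_{\mathcal C}\frac{ds}\delta\le\int_{\mathcal C}\frac{ds}{\delta_0}
+\int_{\mathcal C}\frac{ds}{r+|\cdot-y|}\le N\log\frac{L'}\ell.
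\]
For small $\beta$, all the conditions \eqref{curve} at level $j+1$ hold, except
possibly the one on the distance to $X_{j+1}$. If that one also held, Step 3 would
give $|\omega(z)|\le e^{-\lambda_*}\le\ell$, contrary to \eqref{target}.

So there is a first point $\xi\in\mathcal C$ with
$\dist(\xi,X_{j+1})\le\delta(\xi)/2$. By Step 3, $\xi$ is $\beta^N\lambda$-quiet.
Let $x''$ be a point of $X_{j+1}$ nearest to $\xi$. Since
$|x''-\xi|\le\delta(\xi)/2\le|\xi-x'|/2$, we have \eqref{child}.

If $|x''-\xi|\le P_1r_{j+1}$, then $x''$ is exposed by the ball $B(\xi,r_{j+1})$,
because $r_{j+1}\le\ell r/(8A)$. Otherwise, move along the segment from $\xi$
toward $x''$ until the distance to $x''$ is $P_1r_{j+1}$, and use the function
$\tilde\delta=|\cdot-x''|$. The ball $B(\xi,|x''-\xi|)$ misses
$X_{j+1}\cup\partial\W$, so \eqref{curve} holds for $\tilde\delta$ on this segment.
Also $\xi$ remains quiet, since $\tilde\delta(\xi)\le\delta(\xi)$. By Step 3 the
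endpoint is $\beta^{N}\lambda$-quiet, with a larger $N$. As $P_1\ge4A$, this exposes
$x''$. The claim is proved.

Now take $R=\beta^{-N_6n}\lambda_*$. Then $NV^2\le R\le M^{Nn}$, so \eqref{Rcond}
holds if $N_5$ is large. If $d=3$, the claim with $x=x'=x_0$ contradicts
$X_1=\emptyset$.

If $d\ge4$, apply the claim first with $x'=x$ and $L'=L$, and then with $x'$ equal
to the point just found and $L'=11L$. Thus each $\beta^{N_6j}R$-exposed point of
$X_j$, $j<n$, has two $\beta^{N_6(j+1)}R$-exposed children in $X_{j+1}$. They lie
within $121Lr_j$ of it and are at least $\ell r_j/4$ apart. All descendants of a
child stay within $242Lr_{j+1}$ of that child. For $\beta\le\ell/(2000L)$, the two
children therefore have no common descendant. Starting from $x_0$, we obtain
$2^n>P$ distinct points of $X_n$. This contradicts Proposition \ref{sites}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
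Let $\epsilon\le1/2$ be as in Proposition \ref{gap}, and put
$\rho_i=\epsilon^i\sqrt{t/2}$ for $i\ge0$. Let $k$ be the least index with
$\|u(t)\|_\infty\le1/\rho_k$. For $i<k$, condition \eqref{level} fails with $t_1=t$
and $r=\rho_i$. Hence
\[
\mu|\{|u(t)|>\mu\}|^{1/d}\ge\epsilon^2/2\quad\text{for }
\epsilon/(2\rho_i)<\mu<\epsilon/\rho_i.
\]
These intervals are disjoint, so $\|u(t)\|_{d,q}^q\ge k(\epsilon^2/2)^q$. Since
$\log(1/\epsilon)\le(2\epsilon)^{-q}$, we conclude that
\[
\|u(t)\|_\infty\le\sqrt{2/t}\,\exp\big(k\log(1/\epsilon)\big)
\le2t^{-1/2}\exp\big((\epsilon^{-3}\|u(t)\|_{d,q})^q\big).
\]
Finally, $\epsilon^{-3}\le e^{\Lambda(M)}$ if $N_0$ is large.
\end{proof}

\section{Proof of Theorem \ref{thm1} and Corollary \ref{cor}}\label{sec6}
\begin{proof}[Proof of Theorem \ref{thm1}]
By weak continuity, $\|u(t)\|_d\le K$ for every $t\in[0,T)$, including $t=0$. Let
$T'$ be the supremum of the times $t<T$ such that $u\in L_{d+2}((0,t)\times\W)$ and
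$u$ is classical on compact subintervals of $(0,t)$. By Proposition \ref{strong}
ii) and iii), $T'>0$.

For $t<T'$, apply Theorem \ref{thm2} on $[\delta,t]$ with $M=K$ and $q=d$, and let
$\delta\to0$. After increasing $N_0$, we get \eqref{main} for $t<T'$. Suppose
$T'<T$. Then $\|u(t)\|_{2d}$ stays bounded as $t\uparrow T'$, and Proposition
\ref{strong} i) continues the classical solution beyond $T'$. By iii), the
continuation coincides with $u$, which contradicts the definition of $T'$. So
$T'=T$.

For $\delta>0$, H\"older's and Sobolev's inequalities give
\[
\int_\delta^T\!\!\int_\W|u|^{d+2}\le
NK^2\sup_{\delta<t<T}\|u(t)\|_\infty^{d-2}\int_0^T\|\nabla u\|_2^2\,dt<\infty.
\]
Thus $u\in L_{d+2}((0,T)\times\W)$, also when $T=\infty$. Uniqueness follows from
Proposition \ref{strong} iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Proposition \ref{strong} i) gives $\|u(t)\|_{2d}\ge\epsilon_0(T_*-t)^{-1/4}$. By
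\eqref{lorentz}, $\|u\|_{2d}^2\le N\|u\|_{d,\infty}\|u\|_\infty$. Therefore
\begin{equation}\label{leray}
(T_*-t)^{-1/2}\le N\|u(t)\|_{d,\infty}\|u(t)\|_\infty.
\end{equation}
Let $K(t)=2+\sup_{s\le t}\|u(s)\|_d$. By \eqref{main} and \eqref{leray},
$K(t)\ge\Phi(t)^2$ for $t$ near $T_*$, provided that $c$ is small. Since $\Phi$
increases to infinity, $\|u(t)\|_d/\Phi(t)$ cannot stay bounded. Under
\eqref{weak}, the second assertion follows by inserting Theorem \ref{thm2} with
$q=d$ into \eqref{leray} and taking logarithms.
\end{proof}

\end{document}
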